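\documentclass[reqno,a4paper,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[a4paper,margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{pps}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{THEO}{Theorem}
\renewcommand{\theTHEO}{\Alph{THEO}}
\theoremstyle{definition}
\newtheorem{exm}[thm]{Example}
\setlist[enumerate,1]{label=(\alph*)}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[A band structure theorem]{A band structure theorem for weighted matching polynomials and Lee--Yang zeros}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
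We prove that the matching measure of a $\Z^d$-periodic weighted graph with $p$ vertices per period is supported on at most $p$ intervals, each with mass a multiple of $1/p$. In particular, the matching measure of $\Z^d$ has no gaps. The same argument shows that the Lee--Yang zeros of the ferromagnetic Ising model on $\Z^d$ fill a single arc at every temperature. For the nearest neighbor model this arc is the whole circle exactly at and below the critical temperature. We also obtain lower bounds for the mass of short intervals and show that in two dimensions the magnetization diverges at the Yang--Lee edge.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Let $G$ be a finite simple graph with a real number $r_i$ at each vertex and a negative number $\lambda_{jk}$ at each edge. Its {\it weighted matching polynomial} is
\[\mu(G)(x):=\sum_{M}\prod_{i\notin M}(x-r_i)\prod_{jk\in M}\lambda_{jk},\]
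where $M$ runs over the matchings of $G$ and $i\notin M$ means that $M$ leaves $i$ uncovered. We call $G$ {\it unweighted} if all $r_i=0$ and all $\lambda_{jk}=-1$. Up to a change of variable, $\mu(G)$ is the partition function of the monomer-dimer model.

\begin{THEO}[Heilmann--Lieb~\cite{HL}] All the zeros of $\mu(G)$ are real.
\end{THEO}

Much is known about what happens at a single real number $\theta$. The Gallai--Edmonds theorem of Ku and Wong~\cite{KW} gives the multiplicity of $\theta$ in terms of a canonical partition of the vertices. Spier~\cite{Spier} refined this partition using the signs of the {\it graph continued fractions} $\alpha_i(G):=\mu(G)/\mu(G\setminus i)$, and showed that such signs, taken along a hamiltonian path, count the zeros below $\theta$. Here we study the global question behind these results: which set do the zeros fill when $G$ grows to a lattice?

A locally finite weighted graph $G$ is {\it $\Gamma$-periodic with $p$ orbits} if the group $\Gamma$ acts on $G$ by weight-preserving automorphisms, and the action on the vertices is free and has $p<\infty$ orbits. For $\Gamma=\Z^d$ and large $L$, the {\it torus} $G_L:=G/L\Z^d$ is a simple weighted graph with $pL^d$ vertices. The uniform distribution on the zeros of $\mu(G_L)$ converges to the {\it matching measure} $\rho_G$, whose definition for a general $\Gamma$ is recalled in Section~\ref{periodic}. Ab\'ert, Csikv\'ari and Hubai~\cite{ACH} introduced this measure for lattices and proved that $\rho_{\Z^d}$ has no atoms. The Gallai--Edmonds theory was later extended to infinite graphs, with the following consequence.

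\begin{THEO}[Bencs--M\'esz\'aros~\cite{BM}]\label{noatoms} The matching measure of an infinite connected vertex-transitive unweighted graph has no atoms.
\end{THEO}

This leaves room for the support of $\rho_{\Z^d}$ to have gaps, or even to be a Cantor set. For the adjacency operator of a $\Z^d$-periodic graph, Floquet theory shows that the spectrum consists of at most $p$ bands. The same holds for the universal cover of a finite graph with $p$ vertices, by Sunada's gap labelling theorem~\cite{Sunada,ABS}. Neither result applies to $\rho_{\Z^d}$ for $d\geq 2$, which is a spectral measure of the tree of self-avoiding walks. Our main result is that their conclusion holds nevertheless.

\begin{thm}[Band structure theorem]\label{bands} Let $G$ be $\Gamma$-periodic with $p$ orbits, where $\Gamma$ is $\Z^d$ or, more generally, a finitely generated torsion-free virtually nilpotent group. Then the support of $\rho_G$ is a union of at most $p$ disjoint closed intervals, and the mass of each of them is a multiple of $1/p$.
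\end{thm}

An interval is allowed to be a point. The bound $p$ is attained, and the theorem is false for groups with torsion (Example~\ref{sharp}). Together with Theorem~\ref{noatoms}, it shows that the distribution function of $\rho_{\Z^d}$ maps an interval homeomorphically onto $[0,1]$. To our knowledge this was not known for any $d\geq 2$.

For $\Gamma=\Z^d$ there is a quantitative version. Write $z_G$ for the largest point of $\supp\rho_G$.

\begin{thm}\label{quantitative} Let $G$ be $\Z^d$-periodic with $p$ orbits. There are constants $c,C>0$ such that:
\begin{enumerate}
\item for large $L$, the Hausdorff distance between the zero set of $\mu(G_L)$ and $\supp\rho_G$ is at most $C\log L/L$;
\item if $\theta\notin\supp\rho_G$, then there is an integer $m$ such that, for all large $L$, exactly $mL^d$ zeros of $\mu(G_L)$ lie below $\theta$;
\item if $\theta\in\supp\rho_G$ and $0<\epsilon<1/2$, then $\rho_G([\theta-\epsilon,\theta+\epsilon])\geq c\,(\epsilon/|\log\epsilon|)^d$;
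\item $\limsup_{\epsilon\to 0}\epsilon^{-d/2}\rho_G([z_G-\epsilon,z_G])>0$.
\end{enumerate}
\end{thm}

The proofs use only that the zeros are real and that their power sums are local. For this reason they also apply to the Ising model. Let $J_v=J_{-v}\geq 0$, for $v\in\Z^d\setminus\{0\}$, be couplings that vanish outside $[-R,R]^d$, where $R$ is a positive integer. For $\beta\geq 0$ and $L>2R$ set
\[Z_L(z):=\sum_{S\subseteq(\Z/L\Z)^d}z^{|S|}\exp\Big(-2\beta\sum_{i\in S,\ j\notin S}J_{i-j}\Big).\]
Up to a non-zero factor, $Z_L(e^{-2h})$ is the Ising partition function at inverse temperature $\beta$ and external field $h$.

\begin{THEO}[Lee--Yang~\cite{LY}]\label{leeyang} All the zeros of $Z_L$ lie on the unit circle.
\end{THEO}

The uniform distribution on these zeros converges to the {\it Lee--Yang measure} $\nu_\beta$. Describing it is a long-standing problem. For the nearest neighbor model with $d\geq 2$, the conjectured picture (see~\cite{KG} and the introduction of~\cite{CHJR}) is that $\nu_\beta$ has a density, and that its support is the whole circle below the critical temperature and a single, continuously varying arc above it. This is known at very low temperatures~\cite{BBCKK}. At other temperatures it is known whether the point $z=1$ belongs to the support~\cite{Ott,JN}, but we are not aware of a result excluding gaps elsewhere on the circle. We prove the statements about the support at all temperatures.

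\begin{thm}[Arc theorem]\label{arc} For every $d\geq 1$ there is a continuous function $\varphi:[0,\infty)\to[0,\pi]$ such that
\[\supp\nu_\beta=\{e^{it}:\varphi(\beta)\leq t\leq 2\pi-\varphi(\beta)\}.\]
Moreover, with constants $c,C>0$ depending only on $d$ and $R$:
\begin{enumerate}
\item the Hausdorff distance between the zero set of $Z_L$ and this arc is at most $C\log L/L$;
\item an arc of radius $\epsilon<1/2$ centered at a point of $\supp\nu_\beta$ has mass at least $c\,(\epsilon/|\log\epsilon|)^d$;
\item for the nearest neighbor model with $d\geq 2$ and critical point $\beta_c$, the support is the whole circle if, and only if, $\beta\geq\beta_c$.
\end{enumerate}
\end{thm}

We do not prove that $\nu_\beta$ has a density, nor the corresponding conjecture for $\rho_{\Z^d}$ in~\cite{ACH}.

The idea of the proof is that the zeros of a torus form an equal-weight quadrature formula for the limiting measure, with polynomially many nodes. Such a formula cannot have a node well inside a gap, and it computes the mass on each side of the gap with exponentially small error. The number of nodes on each side is an integer, and comparing tori of coprime sizes quantizes the mass. The last step is inspired by filling constraints for quantum lattice systems~\cite{LSM,Oshikawa,WPVZ}. Peled~\cite{Peled} observed that a gap in the support of a measure can rule out equal-weight formulas with certain numbers of nodes.

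In Section~\ref{periodic} we obtain quadrature formulas from graph continued fractions. In Section~\ref{structure} we prove Theorems~\ref{bands} and~\ref{quantitative}. In Section~\ref{applications} we prove Theorem~\ref{arc}, study the edge of the support in two dimensions and give examples.

\section{Periodic Graph Continued Fractions}\label{periodic}

Let $G$ be a weighted graph, possibly infinite, with bounded degrees and weights. The vertices of the {\it path tree} $T^i_G$ are the self-avoiding paths of $G$ starting at $i$, and each path is adjacent to its extensions by one step. A path inherits the weight of its last vertex, and an edge of $T^i_G$ inherits the weight of the corresponding step. The root is the trivial path.

Consider the self-adjoint operator on $\ell^2(T^i_G)$ with the numbers $r_j$ on the diagonal and the numbers $\sqrt{-\lambda_{jk}}$ on the edges, and let $\rho_{G,i}$ be its spectral measure at the root. The norm of this operator is at most
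\[\sup_j\Big(|r_j|+\sum_{k\sim j}\sqrt{-\lambda_{jk}}\Big).\]
Multiplying all $r_j$ by $a>0$ and all $\lambda_{jk}$ by $a^2$ dilates the measures and the zeros by $a$. So in this section and the next we assume that this bound is at most $1$.

\begin{lem}[Godsil~\cite{Godsil}]\label{godsil} If $G$ is finite, then
\begin{equation}\label{stieltjes}
\frac{1}{\alpha_i(G)(x)}=\int\frac{d\rho_{G,i}(y)}{x-y},
\end{equation}
and the average of $\rho_{G,i}$ over all vertices $i$ is the uniform distribution on the zeros of $\mu(G)$.
\end{lem}
\begin{proof} Godsil's identity says that $\alpha_i(G)=\alpha_i(T^i_G)$; see~\cite[Section 2]{Spier} for the weighted version. The matching polynomial of a forest is the characteristic polynomial of the operator above, so \eqref{stieltjes} is Cramer's rule. The second claim follows from $\mu(G)'=\sum_i\mu(G\setminus i)$.
\end{proof}

For an infinite graph we take \eqref{stieltjes} as the definition of $\alpha_i(G)$. If $G$ is $\Gamma$-periodic and $v_1,\dots,v_p$ represent its orbits, its matching measure is
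\[\rho_G:=\frac1p\sum_{a=1}^p\rho_{G,v_a}.\]

\begin{dfn} Let $\rho$ be a probability measure on $[-1,1]$. A non-empty finite multiset $X\subseteq[-1,1]$ is an \emph{$n$-quadrature} for $\rho$ if
\[\frac{1}{|X|}\sum_{x\in X}f(x)=\int f\,d\rho\]
for every polynomial $f$ of degree at most $2n$. The measure $\rho$ has \emph{type $(K,D)$} if, for every integer $n\geq 2$, it has an $n$-quadrature with at most $Kn^D$ points.
\end{dfn}

For a subgroup $H$ of finite index in $\Gamma$, let $\sys(H)$ be the least distance in $G$ between $v$ and $hv$, over all vertices $v$ and all $h\in H\setminus\{1\}$. If $\sys(H)\geq 3$, then $G/H$ is a simple weighted graph with $p[\Gamma:H]$ vertices, and $G\to G/H$ is a covering map.

\begin{lem}\label{local} If $\sys(H)>n\geq 2$, then the zeros of $\mu(G/H)$ form an $n$-quadrature for $\rho_G$.
\end{lem}
\begin{proof} A walk with at most $n$ steps in $G$ is self-avoiding if, and only if, its projection is. Hence the path tree of $G$ at $i$ agrees up to depth $n$ with the path tree of $G/H$ at the image of $i$. A closed walk of length at most $2n$ from the root does not go below depth $n$, so the two spectral measures have the same moments up to order $2n$. Each $\Gamma$-orbit accounts for $[\Gamma:H]$ vertices of $G/H$. Averaging and using Lemma~\ref{godsil} finishes the proof.
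\end{proof}

To bound $\sys(H)$, let $\Sigma$ be the finite set of all $\gamma\in\Gamma$ such that $v_a$ is adjacent to $\gamma v_b$ for some $a$ and $b$. A walk with $t$ steps from $\gamma v_a$ to $h\gamma v_a$ expresses $\gamma^{-1}h\gamma$ as a product of $t$ elements of $\Sigma$. So, if $|\cdot|$ is the word length for a finite generating set containing $\Sigma$, then
\begin{equation}\label{systole}
\sys(H)\geq\min\{|\gamma^{-1}h\gamma|:\gamma\in\Gamma,\ h\in H\setminus\{1\}\}.
\end{equation}

\section{Band Structure Theorem}\label{structure}

We first show that every node of a quadrature has some mass nearby. On $[-1,1]$ we use the {\it angular distance} $|\arccos x-\arccos y|$, which is at least $|x-y|$. The Chebyshev polynomials are denoted by $T_m$.

\begin{lem}\label{peak} Let $X$ be an $n$-quadrature for $\rho$ with $N$ points, and let $x_0\in X$. Then the points within angular distance $\delta:=\dfrac{\log(16N)}{2n}$ of $x_0$ have $\rho$-mass at least $\dfrac{1}{4N}$.
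\end{lem}
\begin{proof} We may assume that $\delta<\pi$. Consider the square of the classical Dolph--Chebyshev window,
\[W(t):=\left(\frac{T_{2n}\big(\cos(t/2)/\cos(\delta/2)\big)}{T_{2n}\big(1/\cos(\delta/2)\big)}\right)^2.\]
Since $T_{2n}$ is even, $W$ is an even trigonometric polynomial of degree $2n$. It satisfies $0\leq W\leq 1$ and $W(0)=1$. From $1/\cos(\delta/2)\geq\cosh(\delta/2)$ we get $T_{2n}(1/\cos(\delta/2))\geq\cosh(n\delta)$. Therefore $W(t)\leq 4e^{-2n\delta}=1/(4N)$ for $\delta\leq|t|\leq\pi$.

Write $x_0=\cos t_0$ with $t_0\in[0,\pi]$. The formula
\[Q(\cos t):=W(t-t_0)+W(t+t_0)\]
defines a polynomial of degree at most $2n$ with $Q(x_0)\geq 1$ and $0\leq Q\leq 2$ on $[-1,1]$. For $t\in[0,\pi]$, the distance from $t+t_0$ to $2\pi\Z$ is at least $|t-t_0|$. So $Q\leq 1/(2N)$ outside the set $I$ described in the statement, and
\[\frac1N\leq\frac1N\sum_{x\in X}Q(x)=\int Q\,d\rho\leq 2\rho(I)+\frac1{2N}.\qedhere\]
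\end{proof}

The next lemma is where the equality of the weights is used.

\begin{lem}[Integrality]\label{integrality} Let $X_j$ be an $n_j$-quadrature for $\rho$, where $n_j\to\infty$ and $\log|X_j|=o(n_j)$. Let $\theta\notin\supp\rho$ and $k:=\rho((-\infty,\theta))$. Then:
\begin{enumerate}
\item the numbers $e_j:=|\{x\in X_j:x<\theta\}|-k|X_j|$ tend to zero;
\item if the ratios $|X_{j+1}|/|X_j|$ are bounded integers, then $k|X_j|$ is an integer for all large $j$.
\end{enumerate}
\end{lem}
\begin{proof} $(a)$ Let $2\eta$ be the distance from $\theta$ to $\supp\rho$. By Lemma~\ref{peak}, for large $j$ all the points of $X_j$ are within $\eta$ of $\supp\rho$, and so at distance at least $\eta$ from $\theta$.

For $x\in[-1,1]$, let $f_j(x)$ be the probability that the average of $2n_j$ independent $\pm1$ variables with mean $x$ is less than $\theta$. This is a polynomial in $x$ of degree at most $2n_j$. By Hoeffding's inequality, it differs from the indicator of $(-\infty,\theta)$ by at most $e^{-\eta^2n_j}$ when $|x-\theta|\geq\eta$. Applying the quadrature formula to $f_j$ gives
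\[|e_j|\leq 2|X_j|\,e^{-\eta^2n_j}\to 0.\]

$(b)$ The number $e_{j+1}-\frac{|X_{j+1}|}{|X_j|}e_j$ is an integer and tends to zero, so it vanishes for large $j$. From that point on $|e_j|$ is non-decreasing. As it tends to zero, it is zero.
\end{proof}

We now need enough quotients of $G$. For $\Gamma=\Z^d$ the next lemma is immediate: take $H_j=b^j\Z^d$ for a prime $b\neq\ell$.

\begin{lem}\label{subgroups} Let $G$ and $\Gamma$ be as in Theorem~\ref{bands}, and let $\ell$ be a prime. There are subgroups $H_j$ of finite index $m_j$ and integers $n_j\to\infty$ such that $\ell\nmid m_j$, the ratios $m_{j+1}/m_j$ are bounded integers, $\sys(H_j)>n_j$ and $\log m_j=o(n_j)$.
\end{lem}
\begin{proof} Let $\Lambda$ be a nilpotent normal subgroup of finite index $e$ in $\Gamma$. Every finitely generated torsion-free nilpotent group embeds in a group of upper unitriangular integer matrices~\cite{Hall}. Inducing such a representation from $\Lambda$ to $\Gamma$, we may assume that $\Gamma\subseteq GL_s(\Z)$ and that $\Lambda$ is upper unitriangular.

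Fix a prime $b\neq\ell$, and let $\Lambda_j$ consist of the elements of $\Lambda$ congruent to the identity modulo $b^j$. This subgroup is normal in $\Gamma$. The index $[\Lambda:\Lambda_j]$ divides $b^{js^2}$, and $[\Lambda_j:\Lambda_{j+1}]\leq b^{s^2}$. Let $H_j$ be the preimage in $\Gamma$ of a Sylow $\ell$-subgroup of $\Gamma/\Lambda_j$. This Sylow subgroup has order $e_\ell$, the largest power of $\ell$ dividing $e$. Hence
\[m_j=(e/e_\ell)\,[\Lambda:\Lambda_j].\]
This shows that $\ell\nmid m_j$, that the ratios $m_{j+1}/m_j$ are bounded integers, and that $\log m_j=O(j)$.

Suppose that $g\neq 1$ is conjugate to an element of $H_j$. Then $g^e\in\Lambda_j$, and $g^e\neq 1$ because $\Gamma$ is torsion-free. So some entry of $g^e$ has absolute value at least $b^j$. On the other hand, since $\Lambda$ has finite index, $g^e$ is a product of $O(|g|)$ elements of a fixed finite generating set of $\Lambda$. A product of $s$ strictly upper triangular matrices vanishes, so the entries of $g^e$ are $O(|g|^s)$. By \eqref{systole} we conclude that $\sys(H_j)>c\,b^{j/s}$ for some $c>0$, and we take $n_j:=\lfloor c\,b^{j/s}\rfloor$.
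\end{proof}

\begin{proof}[Proof of Theorem~\ref{bands}] Let $\theta\notin\supp\rho_G$ and $k:=\rho_G((-\infty,\theta))$. Given a prime $\ell$, take the subgroups of Lemma~\ref{subgroups}. By Lemma~\ref{local}, for large $j$ the zeros of $\mu(G/H_j)$ form an $n_j$-quadrature for $\rho_G$ with $pm_j$ points. By Lemma~\ref{integrality}, $kpm_j$ is an integer for large $j$. So $kp$ is rational, and its denominator is not divisible by $\ell$. Since $\ell$ is arbitrary, $kp$ is an integer.

Thus the distribution function of $\rho_G$ takes only the values $0,1/p,\dots,1$ on $\R\setminus\supp\rho_G$. It takes different values on different connected components of this set. Hence there are at most $p+1$ components, two of which are unbounded, and both claims follow.
\end{proof}

We turn to the quantitative statements. Lemma~\ref{peak} places the nodes near the support. For the converse, we compare each quadrature with the next one along a dyadic sequence.

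\begin{pps}\label{hausdorff} Let $\rho$ have type $(K,D)$. There are $c,C>0$, depending only on $K$ and $D$, such that in the angular distance:
\begin{enumerate}
\item every $n$-quadrature $X$ for $\rho$ with $n\geq 2$ and $|X|\leq Kn^D$ is within Hausdorff distance $C\log n/n$ of $\supp\rho$;
\item every ball of radius $\epsilon<1/2$ centered at a point of $\supp\rho$ has mass at least $c\,(\epsilon/|\log\epsilon|)^D$.
\end{enumerate}
\end{pps}
\begin{proof} $(a)$ Every point of $X$ is within $O(\log n/n)$ of $\supp\rho$ by Lemma~\ref{peak}. Put $X_0:=X$, and for $j\geq 1$ let $X_j$ be a $2^jn$-quadrature with at most $K(2^jn)^D$ points. Then $X_{j+1}$ is a $2^jn$-quadrature for the uniform distribution on $X_j$. By Lemma~\ref{peak}, each point of $X_{j+1}$ is within
\[\delta_j:=\frac{\log\big(16K(2^{j+1}n)^D\big)}{2^{j+1}n}\]
of $X_j$. So every point of every $X_j$ is within $\sum_j\delta_j=O(\log n/n)$ of $X$. The uniform distributions on the $X_j$ converge to $\rho$ in moments, hence weakly. Therefore the same bound holds for the points of $\supp\rho$.

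$(b)$ Take $n:=\lceil A|\log\epsilon|/\epsilon\rceil$ and an $n$-quadrature $X$ with $|X|\leq Kn^D$. If $A=A(K,D)$ is large enough, then by $(a)$ there is $x_0\in X$ within $\epsilon/2$ of the center, and by Lemma~\ref{peak} the points within $\epsilon/2$ of $x_0$ have mass at least $1/(4Kn^D)$.
\end{proof}

At the edge of the support, polynomials of degree $n$ resolve distances of order $n^{-2}$. This halves the exponent, and a more careful comparison removes the logarithm.

\begin{pps}\label{edge} If $\rho$ has type $(K,D)$ and $E:=\max\supp\rho$, then
\[\limsup_{\epsilon\to 0}\epsilon^{-D/2}\rho([E-\epsilon,E])>0.\]
\end{pps}
\begin{proof} The case $E=-1$ is trivial. Otherwise, after an affine change of variable fixing $-1$, we may assume that $E=1$. The quadratures now lie in a bounded subset of $[-1,\infty)$. Assume, by contradiction, that $\rho([\cos t,1])=o(t^D)$ as $t\to 0$.

Fix an integer $s>D/2$ and consider the power of the Fej\'er kernel
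\[A_m(\cos t):=\left(\frac{\sin(mt/2)}{m\sin(t/2)}\right)^{2s}.\]
This is a polynomial of degree less than $sm$. It is non-negative on $[-1,\infty)$ and at least $(2/\pi)^{2s}$ on $[\cos(1/m),\infty)$. For $0<t\leq\pi$ it satisfies $A_m(\cos t)\leq\min\{1,(\pi/mt)^{2s}\}$. Splitting the range of $t$ into dyadic pieces and using $2s>D$, we get
\begin{equation}\label{fejer}
\int A_m\,d\rho=o(m^{-D}).
\end{equation}

Let $X_j$ be a $2^j$-quadrature with at most $K2^{jD}$ points. Put
\[x_j:=\max X_j,\qquad t_j:=\arccos\min\{x_j,1\},\qquad u_j:=2^jt_j.\]
By weak convergence, $t_j\to 0$.

First, we claim that $u_j\to\infty$. If $u_j\leq U$ along a subsequence, take $m:=\lfloor 2^j/\max\{U,s\}\rfloor$. Then $t_j\leq 1/m$ and $\deg A_m\leq 2^j$, so
\[\frac{(2/\pi)^{2s}}{K2^{jD}}\leq\frac{A_m(x_j)}{|X_j|}\leq\int A_m\,d\rho,\]
which contradicts \eqref{fejer}.

Next, let $j$ be large, so that $t_j$ and $t_{j+1}$ are positive, and suppose that $\Delta:=t_j-t_{j+1}>0$. Take $m:=\lfloor 1/t_j\rfloor$. Then $\deg A_m\leq 2^j$, because $u_j\geq s$. The polynomial
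\[B(x):=T_{2^{j-1}}\left(1+\frac{2(x-x_j)}{1+x_j}\right)^2\]
has degree $2^j$ and is at most $1$ on $[-1,x_j]$. At $x=x_{j+1}$ the argument of the Chebyshev polynomial is at least
\[1+x_{j+1}-x_j\geq 1+2\sin^2(\Delta/2)\geq\cosh(\Delta/2),\]
so $B(x_{j+1})\geq\frac14\exp(2^{j-1}\Delta)$. Both $X_j$ and $X_{j+1}$ integrate $A_mB$ exactly. Therefore
\[\frac{A_m(x_{j+1})B(x_{j+1})}{|X_{j+1}|}\leq\frac1{|X_j|}\sum_{x\in X_j}A_m(x)B(x)\leq\frac1{|X_j|}\sum_{x\in X_j}A_m(x)=\int A_m\,d\rho.\]
By \eqref{fejer} the right side is $O(t_j^D)$. It follows that $\exp(2^{j-1}\Delta)=O(u_j^D)$, and so
\[t_{j+1}\geq t_j\left(1-C\,\frac{\log u_j}{u_j}\right)\]
for a constant $C$. This inequality also holds when $\Delta\leq 0$.

Since $u_j\to\infty$, we get $u_{j+1}\geq\frac32u_j$ for large $j$. Hence the numbers $\log u_j/u_j$ are summable, and $t_j$ is eventually bounded below by a positive constant. This contradicts $t_j\to 0$.
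\end{proof}

\begin{proof}[Proof of Theorem~\ref{quantitative}] By \eqref{systole} there is an integer $R\geq 1$ such that $\sys(L\Z^d)\geq L/R$ for all $L$. By Lemma~\ref{local}, for $L\geq 3R$ the zeros of $\mu(G_L)$ form an $n$-quadrature for $\rho_G$ with $n=\lfloor L/R\rfloor-1$, and it has $pL^d\leq p(2R)^dn^d$ points. So $\rho_G$ has type $(p(2R)^d,d)$. Items $(a)$ and $(c)$ now follow from Proposition~\ref{hausdorff}, and item $(d)$ from Proposition~\ref{edge}.

For $(b)$, the number $m:=p\,\rho_G((-\infty,\theta))$ is an integer by Theorem~\ref{bands}. By Lemma~\ref{integrality}, the number of zeros below $\theta$ is $mL^d+o(1)$. Being an integer, it is eventually equal to $mL^d$.
\end{proof}

\section{Applications}\label{applications}

\subsection{Lee--Yang Zeros of the Ising Model}

To apply the last section we need an analogue of Lemma~\ref{local}. It comes from the standard locality of the Mayer expansion, whose proof we include.

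\begin{lem}\label{mayer} For every $m\geq 1$, the average of $\zeta^{-m}$ over the zeros $\zeta$ of $Z_L$ is the same for all $L>R\max\{m,2\}$.
\end{lem}
\begin{proof} Since $Z_L(0)=1$, the sum of the numbers $\zeta^{-m}$ is $-m$ times the coefficient of $z^m$ in $\log Z_L$. Give each vertex its own variable and write
\[Z_L=\sum_Sw(S)\prod_{i\in S}z_i,\qquad w(S)=\exp\Big(-2\beta|S|\sum_vJ_v+2\beta\sum_{i,j\in S,\ i\neq j}J_{i-j}\Big).\]
Call $i$ and $j$ adjacent if $J_{i-j}>0$. For a set $U$ of vertices, let $c_m(U)$ be the sum of the coefficients in $\log Z_L$ of the monomials of degree $m$ that involve exactly the variables in $U$. It can be computed after setting all other variables to zero, so it depends only on the couplings inside $U$. If $U$ is disconnected, the resulting polynomial factors over the components of $U$, and $c_m(U)=0$.

By translation invariance, the coefficient of $z^m$ in $L^{-d}\log Z_L$ is therefore the sum of $c_m(U)/|U|$ over the connected sets $U$ that contain the origin and have at most $m$ elements. Two distinct points of $\Z^d$ that are congruent modulo $L$ are at graph distance at least $L/R>m$. So these sets, with their couplings, correspond bijectively to the analogous sets in $\Z^d$, and the sum does not depend on $L$.
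\end{proof}

By Theorem~\ref{leeyang}, this lemma also proves that the limit $\nu_\beta$ exists. Both $\nu_\beta$ and the zero set of $Z_L$ are invariant under complex conjugation. Let $\rho_\beta$ be the image of $\nu_\beta$ under $\zeta\mapsto\re\zeta$.

\begin{proof}[Proof of Theorem~\ref{arc}] On the unit circle, $T_m(\re\zeta)=\re\zeta^{-m}$. So Lemma~\ref{mayer} shows that the real parts of the zeros of $Z_L$ form an $n$-quadrature for $\rho_\beta$ whenever $L>2Rn$. Taking the largest such $n$, we have $L^d\leq(4R)^dn^d$. In particular $\rho_\beta$ has type $((4R)^d,d)$ for every $\beta$. The angular distance between real parts is arc length on the upper half-circle. Hence items $(a)$ and $(b)$, with $\supp\nu_\beta$ in place of the arc, follow from Proposition~\ref{hausdorff} and the symmetry under conjugation.

Let $\theta\notin\supp\rho_\beta$ and $k:=\rho_\beta((-\infty,\theta))$. Lemma~\ref{integrality}, applied with $L=2^j$ and with $L=3^j$, shows that $k2^{jd}$ and $k3^{jd}$ are integers for large $j$. So $k\in\{0,1\}$, and $\supp\rho_\beta$ is an interval. Replacing $S$ by its complement shows that $Z_L$ is palindromic, so $Z_L(-1)=0$ for odd $L$. By $(a)$, the point $-1$ belongs to the support. Thus $\supp\rho_\beta=[-1,\cos\varphi(\beta)]$ for some $\varphi(\beta)\in[0,\pi]$, which is the claimed description of $\supp\nu_\beta$.

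The least $t\geq 0$ with $Z_L(e^{it})=0$ is a continuous function of $\beta$. By $(a)$ it converges to $\varphi(\beta)$ uniformly in $\beta$. So $\varphi$ is continuous.

It remains to prove $(c)$. Let $V(z):=\int\log|z-\zeta|\,d\nu_\beta(\zeta)$. The pressure $\psi$ is a continuous function of the real field $h$, and up to an additive constant
\begin{equation}\label{pressure}
\psi(h)=h+V(e^{-2h})\qquad\text{for }h\neq 0.
\end{equation}
If $\varphi(\beta)>0$, then $\psi$ is analytic at $h=0$. For $\beta>\beta_c$ the spontaneous magnetization is positive and $\psi$ has a corner at $0$, so $\varphi(\beta)=0$. By continuity, $\varphi(\beta_c)=0$ as well.

The converse is known~\cite{JN}, and we recall the argument. Ott~\cite{Ott} proved that for $\beta<\beta_c$ the pressure is analytic at $h=0$. On each of the half-planes $\re h>0$ and $\re h<0$, the right side of \eqref{pressure} is the real part of a holomorphic function that is real on the real axis. Near $0$, both holomorphic functions must agree with the Taylor series of $\psi$. So near $z=1$ the function $V$ agrees almost everywhere with a harmonic function, and $\nu_\beta=\Delta V/2\pi$ vanishes there. Hence $\varphi(\beta)>0$.
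\end{proof}

\subsection{The Largest Zero in Two Dimensions}

In a finite connected graph, every graph continued fraction vanishes at the largest zero of the matching polynomial~\cite[Section 4]{Spier}. The analogous statement is false for regular trees of degree at least three, where the matching measure has a square-root edge. It is true for the square and triangular lattices.

\begin{cor}\label{critical} If $G$ is $\Z^2$-periodic, then
\[\int\frac{d\rho_G(y)}{z_G-y}=\infty.\]
If there is only one orbit, then $\alpha_i(G)(x)\to 0$ as $x$ decreases to $z_G$.
\end{cor}
\begin{proof} If the integral were finite, we would have
\[\rho_G([z_G-\epsilon,z_G])\leq\epsilon\int_{[z_G-\epsilon,z_G]}\frac{d\rho_G(y)}{z_G-y}=o(\epsilon),\]
contradicting item $(d)$ of Theorem~\ref{quantitative}. The second claim follows from \eqref{stieltjes} by monotone convergence.
\end{proof}

Now consider the nearest neighbor Ising model with $d\geq 2$ and $0<\beta<\beta_c$. The coefficient of $z$ in $Z_L$ shows that the mean of $\nu_\beta$ is $-\exp(-2\beta\sum_vJ_v)>-1$, so $0<\varphi(\beta)<\pi$. The point $e^{i\varphi(\beta)}$ is the {\it Yang--Lee edge}. Its exponent $\sigma$, if it exists, is defined by requiring the mass within $\epsilon$ of the edge to be $\epsilon^{1+\sigma+o(1)}$~\cite{Fisher}. Differentiating \eqref{pressure} gives the magnetization
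\[\mathsf m(z)=\int\frac{\zeta+z}{\zeta-z}\,d\nu_\beta(\zeta),\]
which is holomorphic outside the arc.

\begin{cor}\label{yanglee} If the exponent $\sigma$ exists, then $\sigma\leq d/2-1$. For $d=2$, without any such assumption, $|\mathsf m(e^{it})|\to\infty$ as $t$ increases to $\varphi(\beta)$.
\end{cor}
\begin{proof} The cosine is bi-Lipschitz near $\varphi(\beta)$, so the first claim is Proposition~\ref{edge} applied to $\rho_\beta$. For $0<t<\varphi(\beta)$, pairing $\zeta$ with its conjugate gives
\[|\mathsf m(e^{it})|=\sin t\int\frac{d\rho_\beta(y)}{\cos t-y}.\]
For $d=2$ this tends to infinity, by the proof of Corollary~\ref{critical}.
\end{proof}

A divergence at the edge in two dimensions was predicted by Kortman and Griffiths~\cite{KG}, and conformal field theory predicts $\sigma=-1/6$~\cite{Cardy}. Corollary~\ref{yanglee} does not reach this value, but it rules out the mean-field value $\sigma=1/2$.

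\subsection{Examples}

The hypercubic, triangular, face-centered cubic and body-centered cubic lattices have one orbit under translations. So the support of each of their matching measures is an interval, for any choice of translation-invariant weights. The next example uses a non-abelian group.

\begin{exm} The vertices of the diamond lattice are the points $(x,y,z)\in\Z^3$ whose coordinates have the same parity and have sum $0$ or $3$ modulo $4$, and its edges join nearest neighbors. There are two orbits under translations. However, the translations by $(2,\pm2,0)$ and the screw motion $(x,y,z)\mapsto(1-y,1+x,z+1)$ generate a torsion-free virtually abelian group that acts freely and transitively. By Theorem~\ref{bands}, the support of the matching measure is an interval.
\end{exm}

\begin{exm} Let $G$ be as in Theorem~\ref{bands}, with all $r_i=0$ and $p$ odd. Path trees are bipartite, so $\rho_G$ is symmetric about the origin. A gap at the origin would then have mass $1/2$ on each side, which is not a multiple of $1/p$. So $0\in\supp\rho_G$. In other words, whatever the periodic edge weights, the zeros of the monomer-dimer model accumulate at the close-packing point.
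\end{exm}

\begin{exm}\label{sharp} Godsil and Gutman~\cite{GG} observed that the matching polynomial of a finite graph is the expected characteristic polynomial of the symmetric matrix with diagonal entries $r_i$ and entries $\pm\sqrt{-\lambda_{jk}}$ on the edges, with independent uniform signs. So $\mu$ does not vanish at a point where all these characteristic polynomials are non-zero and have the same sign.

Let $G$ be $\Z^d$-periodic and put $w:=\max_j\sum_{k\sim j}\sqrt{-\lambda_{jk}}$. Choose the weights $r_{v_1},\dots,r_{v_p}$ more than $2w$ apart. Applied to the tori, the observation above shows that $\rho_G$ is supported in the $p$ disjoint intervals $[r_{v_a}-w,r_{v_a}+w]$. Each of them has positive mass, since $\rho_{G,v_a}$ has mean $r_{v_a}$ and variance at most $w^2$. So the bound of $p$ intervals in Theorem~\ref{bands} is attained.

Finally, take two unweighted copies of $\Z^d$ and join corresponding vertices by edges of weight $-b^2$, with $b>2d$. The group $\Z/2\Z\times\Z^d$ acts freely and transitively on the vertices. For every choice of signs on a torus, the matrix of the new edges has the eigenvalues $b$ and $-b$ equally often, and the matrix of the other edges has norm at most $2d$. So the matching measure vanishes on $(2d-b,b-2d)$. Being symmetric, it has disconnected support. This shows that Theorem~\ref{bands} fails for groups with torsion.
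\end{exm}

\end{document}
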